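\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\mathbf{a}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\se}{\subseteq}
\newcommand{\inv}{^{-1}}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Kazhdan--Lusztig cells and finite automata]{Kazhdan--Lusztig cells and finite automata\\
in arbitrary Coxeter systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

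\begin{abstract}
A subset of a Coxeter group is called \emph{regular} if a finite automaton recognizes the reduced
words of its elements. We prove Casselman's conjecture that all left, right and two-sided
Kazhdan--Lusztig cells are regular, for every Coxeter group of finite rank. The proof rests on two
finiteness theorems: Lusztig's $\la$-function and the two-sided cells are determined by a finite
list of factors, which we call \emph{nuclei}, and each one-sided cell has only finitely many minimal
elements in the weak order. It follows that every cell has a rational length generating function.
\end{abstract}
\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system with $S$ finite. Kazhdan and Lusztig \cite{KL} used their basis of
the Hecke algebra to divide $W$ into left, right and two-sided cells, and Lusztig attached to each
$w\in W$ an integer $\la(w)$ that is the basic invariant of these cells \cite{Lusztig}. When $W$ is
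infinite, both definitions involve infinitely many Kazhdan--Lusztig polynomials, so it is far from
clear that the cell of an element can be read off from a reduced word. Casselman nevertheless
conjectured that for every one- or two-sided cell, the reduced words of its elements form a regular
language; see \cite[Conjecture 1.1]{BGS}. Our aim is to prove this conjecture, together with a
structure theorem for cells that explains it.

We first recall what is known. Gunnells \cite{Gunnells} proved the conjecture for affine Weyl groups.
Belolipetsky, Gunnells and Scott \cite{BGS} deduced it for hyperbolic polygon groups from a
conjectural description of their cells. Explicit results on cells are available for several other
families, including right-angled groups \cite{Belolipetsky}, groups with complete Coxeter diagrams
\cite{XiComplete,Xie} and groups of rank 3 \cite{GaoXie}. For general $W$, the positivity theorem of
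Elias and Williamson \cite{EW} and the boundedness theorem of Chen and Hu \cite{ChenHu} establish
Lusztig's properties P1--P15. These properties relate the cells to the $\la$-function but do not
describe either in terms of words.

Our starting point is the work of Green and Xu \cite{GreenXu} on irreducible systems with finitely
many elements of $\la$-value 2. They showed that each right cell of $\la$-value 2 in such a system
consists of the elements of $\la$-value 2 that begin with a certain \emph{stub}, and they used this to
count the cells. To state an analogue for all $\la$-values and all systems, call $z$ a \emph{factor}
of $w$ if $w=xzy$ with $l(w)=l(x)+l(z)+l(y)$. We call $z$ a \emph{prefix} if we can take $x=1$, and a
\emph{suffix} if we can take $y=1$. Factors of $w$ have $\la$-value at most $\la(w)$. We say that $w$
is a \emph{left stub}, a \emph{right stub} or a \emph{nucleus} if all its proper prefixes, suffixes or
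factors, respectively, have $\la$-value less than $\la(w)$. In the setting of \cite{GreenXu}, the
stubs of $\la$-value 2 in this sense are exactly the stubs of that paper.

\begin{thm}\label{thm:main1}
Let $(W,S)$ be any Coxeter system of finite rank.
\begin{enumerate}
\item \textup{Nuclei determine the $\la$-function (Theorem \ref{thm:nuclei} \& Corollary
\ref{coro:cells}):}\\
There are only finitely many nuclei in $W$, and $\la(w)$ is the largest $\la$-value of a nucleus that
is a factor of $w$.
\item \textup{Nuclei determine two-sided cells (Corollary \ref{coro:cells}):}\\
A two-sided cell of $\la$-value $k$ consists of the elements that have one of its nuclei as a factor
and have no nucleus of $\la$-value greater than $k$ as a factor.
\item \textup{Stubs determine one-sided cells (Theorem \ref{thm:stubs} \& Corollary
\ref{coro:cells}):}\\
A right cell of $\la$-value $k$ contains only finitely many left stubs. It consists of the elements
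of $\la$-value $k$ that have one of these stubs as a prefix. The symmetric statement holds for left
cells.
\end{enumerate}
\end{thm}

Call a set $X\se W$ \emph{regular} if the set of all reduced words of its elements is accepted by a
finite automaton. Our second theorem contains Casselman's conjecture.

\begin{thm}\label{thm:main2}
Let $(W,S)$ be any Coxeter system of finite rank, and put $W_k=\{w\in W:\la(w)=k\}$.
\begin{enumerate}
\item \textup{Cells are regular (Theorem \ref{thm:regular}):}\\
Every left, right and two-sided cell of $W$ is regular, and so is every set $W_k$.
\item \textup{One automaton computes the $\la$-function (Corollary \ref{coro:count}):}\\
There is a finite automaton whose final state, on any reduced word for any $w\in W$, determines
$\la(w)$ and the two-sided cell of $w$.
\item \textup{Cells can be counted (Corollary \ref{coro:count}):}\\
If $X$ is a cell or one of the sets $W_k$, then $\sum_{w\in X}t^{l(w)}$ is a rational function of
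$t$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main1} bears on two older problems. The first concerns the hypothesis, a variant of
a conjecture in \cite[\S13.12]{Lusztig}, that $\la(w)$ is always attained on a factor lying in a
finite standard parabolic subgroup. Shi \cite{Shi} disproved this in type $\tilde A_{10}$, and
Belolipetsky and Gunnells \cite[\S2]{BG} asked how badly it can fail. Part (1) shows that $\la(w)$ is
always attained on a factor of bounded length. Note also that every two-sided cell contains a
nucleus, so there are finitely many two-sided cells. The second problem is Lusztig's question of
whether one-sided cells are connected in the weak order. Xi \cite{XiConnected} proved that in affine
Weyl groups they have finitely many connected components, and Part (3) gives this conclusion for all
$W$. In affine Weyl groups the finiteness assertions of Theorem \ref{thm:main1} are automatic, because
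the weak order has no infinite antichains. Every other infinite irreducible Coxeter group does have
such antichains \cite{Hultman}.

We now describe the method. If there were infinitely many nuclei, they would accumulate along an
infinite reduced word, which we may take to be minimal. The $\la$-value of an element is detected by
leading terms of products $T_qT_p$ in the Hecke algebra. We show that if such a product is supported
far out along the infinite word, then its leading terms cannot be lost whenever an initial segment of
the word is deleted (Theorem \ref{thm:cancellation}). This contradicts the minimality of a nucleus.
To pass to automata, we prove that the elements with a given factor form a regular set. Both
arguments use compactness, and we do not obtain an explicit bound on the lengths of nuclei.

Several ingredients have earlier sources. We expand $T_qT_p$ over folded galleries as in
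\cite{ChenHu}, and we use descending induction on $\la$-values as in \cite{Xie}. The order on infinite
reduced words comes from \cite{LP,LT}, and its minimal elements were studied in \cite{Wang}. Our
dichotomy between affine and non-affine words is in the spirit of Krammer \cite{Krammer} and Caprace
\cite{Caprace}. The idea of deriving regularity from a description by factors is due to \cite{BGS},
where the regularity of factor conditions is proved for word hyperbolic groups.

The paper has four further sections. Section \ref{sec:background} collects facts about roots, cells
and automata. In Section \ref{sec:cells} we prove Theorem \ref{thm:main1}, and in Section
\ref{sec:automata} we prove Theorem \ref{thm:main2}. Both sections use a geometric result, Theorem
\ref{thm:rays}, whose proof is postponed to Section \ref{sec:geometry}.

\section{Background}\label{sec:background}

We fix notation and state the known results that we need. Throughout, $S$ is finite, and $(W,S)$ may
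be reducible.

\subsection{Coxeter systems and roots}
We write $w=x\cdot y$ to indicate that $w=xy$ and $l(w)=l(x)+l(y)$. The left and right descent sets of
$w$ are $\call(w)$ and $\calr(w)$, and $\supp(w)$ is the set of letters in a reduced word for $w$. For
$J\se S$, let $W_J=\ip{J}$, and let $J^\perp$ be the set of generators outside $J$ that commute with
all of $J$. We call $J$ \emph{affine} if $W_J$ is an irreducible affine Weyl group.

Let $V$ be the real vector space with basis $\{\alpha_s:s\in S\}$ and bilinear form
$\ip{\alpha_s,\alpha_t}=-\cos(\pi/m(s,t))$. Let $\Phi=\Phi^+\sqcup-\Phi^+$ be the root system, and
let $s_\alpha$ be the reflection in $\alpha\in\Phi$. The \emph{height} $\hgt$ of a vector is the sum
of its coefficients, and its \emph{support} is the set of $s$ for which the coefficient of $\alpha_s$
is nonzero. Let $V_J$ be the span of $\{\alpha_s:s\in J\}$ and $\Phi_J=\Phi\cap V_J$. Recall that
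$W_J$ preserves $\Phi^+\setminus\Phi_J$. The \emph{inversion set} of $w$ is
\[
N(w)=\{\alpha\in\Phi^+:w\inv\alpha<0\}.
\]
A root $\alpha$ \emph{dominates} a root $\beta$, written $\alpha\succeq\beta$, if $w\alpha<0$ implies
$w\beta<0$ for all $w\in W$.

\begin{prop}\label{prop:roots}\leavevmode
\begin{enumerate}
\item An element $x$ is a prefix of $y$ if and only if $N(x)\se N(y)$, and then
$N(y)=N(x)\sqcup xN(x\inv y)$. In general, $l(x\inv y)$ is the size of the symmetric difference of
$N(x)$ and $N(y)$. The set $N(w)$ spans $V_{\supp(w)}$. In the prefix order, every set with an upper
bound has a join.
\item Dominance is a $W$-invariant partial order on $\Phi$ that is reversed by negation. Two roots are
comparable if and only if their inner product is at least $1$. A root that dominates a positive root
is positive, and a simple root dominates no other positive root.
\item The set $N(w)$ contains every positive root dominated by one of its members, and
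$\ip{\alpha,\beta}>-1$ for all $\alpha,\beta\in N(w)$. If $\alpha\succeq\beta>0$, then
$\beta\in N(s_\alpha)$, and hence $\supp(\beta)\se\supp(\alpha)$.
\item For each $n$, the set $\Sigma_n$ of positive roots that dominate at most $n$ other positive
roots is finite.
\item There is $\varepsilon>0$ such that every nonzero inner product of two roots has absolute value
at least $\varepsilon$. A positive root has connected support, and its nonzero coefficients are at
least $1$. Only finitely many positive roots lie below a given height.
\item Let $J$ be connected with $W_J$ infinite. There are $\delta\in V_J$, with positive coefficients
on $J$, and $c>0$ such that
$\ip{\delta,\beta}\le-c$ for all $\beta\in\Phi^+\setminus\Phi_{J\cup J^\perp}$.
\item A connected set $J$ is affine if and only if the radical of $V_J$ contains a nonzero vector
with nonnegative coefficients. In this case the form on $V_J$ is positive semidefinite, and we may
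take $\delta$ in \textup{(6)} to span its radical. Moreover, $\Phi_J$ has finitely many classes modulo
$\R\delta$, and for $\alpha,\beta\in\Phi_J$ we have $\alpha\succeq\beta$ if and only if
$\alpha-\beta\in\R_{\ge0}\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), see \cite[Chapters 3--4]{BB}. For (2), see \cite{BH} and \cite[Lemma 3.2]{Fu}. Part (3)
follows, since positive roots with $\ip{\alpha,\beta}\le-1$ satisfy $\alpha\succeq-\beta$. Part (4) is
\cite[Theorem 2.8]{BH} for $n=0$ and \cite[Corollary 3.9]{Fu} in general. For (5), see
\cite[Proposition 4.5.5]{BB} and \cite{Brink}; the last claim holds because some simple reflection
lowers the height of a nonsimple positive root by at least $2\varepsilon$. For (6), take the
Perron--Frobenius vector of $J$. It satisfies $\ip{\delta,\alpha_s}\le0$ for all $s\in S$, strictly if
$s\notin J\cup J^\perp$, so (5) applies. For (7), see \cite[\S\S2.6, 6.5]{Humphreys}.
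\end{proof}

Parts (1)--(3) will be used without further comment.

\subsection{Cells and the $\la$-function}
Let $H$ be the Hecke algebra over $\Z[v,v\inv]$, with standard basis $\{T_w\}$ and relations
$T_s^2=1+\xi T_s$, where $\xi=v-v\inv$. An element of $H$ is \emph{supported in} $X\se W$ if it is a
combination of the $T_w$ with $w\in X$. Put $\calo=\Z[v\inv]$. The Kazhdan--Lusztig basis satisfies
$C_w\in T_w+\sum_{y<w}v\inv\calo T_y$, where $<$ is the Bruhat order. Write
$C_xC_y=\sum_zh_{x,y,z}C_z$. Then $\la(z)$ is the largest degree of $h_{x,y,z}$ as $x,y$ vary, and
$\gamma_{x,y,z\inv}$ is the coefficient of $v^{\la(z)}$ in $h_{x,y,z}$. We denote the cell
equivalences by $\sim_L$, $\sim_R$ and $\sim_{LR}$; see \cite[Chapter 8]{Lusztig}.

By the main theorem of \cite{ChenHu}, there is an integer $n_0\ge1$ such that the coefficients of all
products $T_xT_y$ in the standard basis have degree at most $n_0$. Together with \cite{EW}, this makes
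the results of \cite[Chapters 13--15]{Lusztig} unconditional.

\begin{prop}\label{prop:facts}\leavevmode
\begin{enumerate}
\item The function $\la$ is constant on two-sided cells, invariant under inversion and at most $n_0$.
For each $k$, the elements $C_z$ with $\la(z)\ge k$ span a two-sided ideal of $H$.
\item If $z$ is a factor of $w$, then $\la(z)\le\la(w)$. If equality holds, then $z\sim_{LR}w$; in
addition $z\sim_Rw$ if $z$ is a prefix, and $z\sim_Lw$ if $z$ is a suffix.
\item If $x\sim_Ly$, then $\calr(x)=\calr(y)$. If $\gamma_{x,y,z}\ne0$, then $x\sim_Ly\inv$ and
$\la(x)=\la(z)$.
\item Each left cell contains a unique distinguished involution $d$. If $y\sim_Ld$, then
$\gamma_{y,d,z\inv}$ equals $1$ for $z=y$ and $0$ otherwise. Also $\gamma_{y\inv,y,d}=1$, so
$l(d)\le2l(y)$.
\item The $\la$-function of $W_J$ is the restriction of that of $W$, and distinguished involutions of
$W_J$ are distinguished in $W$. If $x\sim_Ry$ in $W_J$ and $\calr(w)\cap J=\emptyset$, then
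$wx\sim_Rwy$ in $W$.
\item In a direct product, $\la$ is additive, and the left cells and distinguished involutions are
the products of those of the factors.
\item An affine Weyl group has finitely many left cells and finitely many right cells.
\end{enumerate}
\end{prop}

\begin{proof}
Parts (1)--(5) follow from P1--P14 and from \S\S8.6, 9.11 and 13.5--13.7 of \cite{Lusztig}. Part (6)
holds because the Kazhdan--Lusztig basis of a product is the product of the bases. Part (7) is
\cite[Theorem 2.2]{LusztigII}.
\end{proof}

\subsection{Regular sets}
Call $(p,q)\in W\times W$ a \emph{reduced pair} if $N(p)\cap N(q)=\emptyset$, that is, if
$p\inv q=p\inv\cdot q$. For $X\se W$, let $P(X)$ be the set of reduced pairs with $p\inv q\in X$. Call
a subset of $W\times W$ \emph{rectangular} if it is a finite union of product sets $A\times B$. The
Myhill--Nerode theorem says that $X$ is regular if and only if $P(X)$ is rectangular. Rectangular sets
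are closed under Boolean operations, and regular sets are closed under finite unions, differences and
inversion. The following lemma is known; see \cite{BH,HNW}.

\begin{lemma}\label{lemm:cones}
For each $z\in W$, the set of elements with prefix $z$ is regular. In particular, $W$ is regular.
\end{lemma}

\begin{proof}
Choose $n$ with $N(z)\se\Sigma_n$. Read a word from right to left, keeping $N(w)\cap\Sigma_n$ as the
state. The word stays reduced on reading $s$ if and only if $\alpha_s\notin N(w)$, and then
$N(sw)=\{\alpha_s\}\sqcup sN(w)$. For $\beta\in N(w)$, the root $s\beta$ dominates at least as many
positive roots as $\beta$ does. Hence the new state is determined by $s$ and the old state.
\end{proof}

\section{Kazhdan--Lusztig cells via stubs and nuclei}\label{sec:cells}

In this section we prove Theorem \ref{thm:main1}. We introduce minimal rays in
\S\ref{sec:rays}, and find products in $H$ that are supported far out along a ray in
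\S\ref{sec:remote}. The main step is Theorem \ref{thm:cancellation}, from which we deduce the
finiteness theorems in \S\ref{sec:finiteness}.

\subsection{Minimal rays}\label{sec:rays}

\begin{definition}
A \emph{ray} is an infinite word $\omega=s_1s_2\cdots$ whose initial segments are all reduced. We put
$x_i=s_1\cdots s_i$ and $N(\omega)=\bigcup_iN(x_i)$, and we let $\Omega_i$ be the set of elements of
$W$ with prefix $x_i$. The ray is \emph{minimal} if no ray $\omega'$ has
$N(\omega')\subsetneq N(\omega)$.
\end{definition}

\begin{lemma}\label{lemm:konig}
For every infinite set $X\se W$ there is a minimal ray such that $X\cap\Omega_i$ is infinite for all
$i$.
\end{lemma}

\begin{proof}
K\"onig's lemma gives a ray $\omega$ with this property, and every ray $\omega'$ with
$N(\omega')\se N(\omega)$ inherits it. Consider a chain of inversion sets of rays. As $W$ has finitely
many elements of each length, the intersection of the chain contains sets $N(x)$ with $l(x)$
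arbitrarily large. By K\"onig's lemma it contains the inversion set of a ray, so Zorn's lemma applies.
\end{proof}

The following notation is attached to a minimal ray $\omega$. Let $J$ be the set of letters that occur
infinitely often in $\omega$, and let $Q=J\cup J^\perp$. Fix $i_0$ with $s_i\in J$ for all $i>i_0$,
and put $u=x_{i_0}$. The roots in $N(\omega)\setminus N(u)$, which lie in $u\Phi_J$, are called
\emph{late}. The roots in $u(\Phi^+\setminus\Phi_Q)$ are called \emph{exit roots}. Each
$y\in\Omega_{i_0}$ factors uniquely as
\[
y=u\cdot y_J\cdot y_\perp\cdot y_\infty,\qquad
y_J\in W_J,\quad y_\perp\in W_{J^\perp},\quad\call(y_\infty)\cap Q=\emptyset .
\]
We put $\hat y=uy_Jy_\perp$. The exit roots in $N(y)$ are the roots in $N(y)\setminus N(\hat y)$. If
$y\in\Omega_m$ with $m\ge i_0$, then $uy_J$ and $\hat y$ also lie in $\Omega_m$.

The next theorem is proved in Section \ref{sec:geometry}.

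\begin{thm}\label{thm:rays}
Let $\omega$ be a minimal ray.
\begin{enumerate}
\item The set $J$ is connected, and each root in $N(\omega)$ is dominated by infinitely many roots in
$N(\omega)$.
\end{enumerate}
Given a late root $\alpha$ and $C\ge1$, there are $m\ge i_0$ and a finite set $E\se\Phi$ such that the
following hold for all $y\in\Omega_m$.
\begin{enumerate}[start=2]
\item We have $\ip{\alpha,\beta}\ge C$ for every exit root $\beta\in N(y)$.
\item If $J$ is not affine, then every root in $N(y)\cap u\Phi_J$ outside $E$ dominates $\alpha$.
\item If $J$ is not affine and $y_\infty=1$, then $\ip{\alpha,-y\alpha_r}\ge C$ for some
$r\in\calr(y_J)$.
\end{enumerate}
\end{thm}

We record two consequences of Part (1) alone.

\begin{corollary}\label{coro:deep}\leavevmode
\begin{enumerate}
\item For all $i$ and $n$ there is $m$ such that $yw\in\Omega_i$ whenever $y\in\Omega_m$ and
$l(w)\le n$.
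\item For all large $i$, an element $y\in W$ lies in $\Omega_i$ if and only if $u\inv x_i$ is a prefix
of $u\inv y$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), choose $m$ so that each root in $N(x_i)$ is dominated by more than $n$ roots in $N(x_m)$. At
most $n$ of these are missing from $N(yw)$. For (2), if $u\inv x_i$ is a prefix of $u\inv y$, then
$N(y)$ contains the late roots in $N(x_i)$. For large $i$ every root in $N(u)$ is dominated by one of
these, so $y\in\Omega_i$. The converse is clear.
\end{proof}

\subsection{Remote descents}\label{sec:remote}
The following lemma gives a condition under which an inversion of $y$ survives in every term of a
product $T_yT_p$, however long $p$ may be.

\begin{lemma}\label{lemm:folds}
Let $y\in W$, $r\in\calr(y)$ and $\alpha\in N(y)$, and suppose that
$\ip{\alpha,-y\alpha_r}\ge3^{n_0}$. If $r\notin\call(p)$, then $T_yT_p$ is supported in
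$\{z:\alpha\in N(z)\}$.
\end{lemma}

\begin{proof}
Let $p=t_1\cdots t_n$ be a reduced word. Then $T_yT_p=\sum\xi^fT_{z_n}$, summed over the sequences
$y=z_0,z_1,\dots,z_n$ in which either $z_j=z_{j-1}t_j$, or $z_j=z_{j-1}$ and $t_j\in\calr(z_{j-1})$.
Steps of the second kind are \emph{folds}, and $f$ is their number. Leading terms in this sum cannot
cancel, so $f\le n_0$.

Fix such a sequence, and let $f_j$ be the number of folds among its first $j$ steps. Put
$\sigma_j=-z_j\inv\alpha$ and $w_j=t_j\cdots t_1r$, and note that the latter word is reduced. We show
by induction that there is $\kappa_j\in N(w_j)$ with
\[
\sigma_j\succeq\kappa_j,\qquad\ip{\sigma_j,\kappa_j}\ge3^{n_0-f_j}.
\]
This implies $\sigma_n>0$, which is the assertion. We take $\kappa_0=\alpha_r$, and if step $j$ is not
a fold we take $\kappa_j=t_j\kappa_{j-1}$.

Suppose that step $j$ is a fold. Write $t=t_j$, $\sigma=\sigma_{j-1}=\sigma_j$, $\kappa=\kappa_{j-1}$
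and $K=3^{n_0-f_j}\ge1$, so that $\ip{\sigma,\kappa}\ge3K$. Let $b=\ip{\sigma,\alpha_t}$ and
$e=\ip{\kappa,\alpha_t}$. Both $\sigma$ and $\alpha_t$ lie in $N(z_{j-1}\inv)$, so $b>-1$. We have
$e<1$, because $\alpha_t\notin N(w_{j-1})$. We also have $e>-1$, since otherwise
$\sigma\succeq\kappa\succeq-\alpha_t$ and $b\le-1$.

If $b\ge K$, take $\kappa_j=\alpha_t$. Otherwise $|b|\le K$, and $\kappa_j=t\kappa$ satisfies
\[
\ip{\sigma,t\kappa}=\ip{\sigma,\kappa}-2be\ge K.
\]
Thus $\sigma$ and $t\kappa$ are comparable. If $t\kappa\succeq\sigma$, then $t\kappa\succeq\kappa$, so
$1\le\ip{t\kappa,\kappa}=1-2e^2$ and $t\kappa=\kappa$. Hence $\sigma\succeq t\kappa$ in either case.
\end{proof}

We fix a minimal ray until the end of \S\ref{sec:cancellation}.

\begin{definition}
A right descent $r$ of $y\in\Omega_i$ is \emph{$i$-remote} if $yr\in\Omega_i$ and $T_yT_p$ is supported
in $\Omega_i$ for all $p$ with $r\notin\call(p)$.
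\end{definition}

\begin{corollary}\label{coro:remote}
For each $i$ there is $m\ge\max(i,i_0)$ such that the following hold for all $y\in\Omega_m$. Every
right descent of $y_\infty$ is an $i$-remote descent of $y$. If $J$ is not affine and $y_\infty=1$,
then some right descent of $y_J$ is an $i$-remote descent of $y$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:rays}.(1) there is a finite set $Z$ of late roots such that each root in $N(x_i)$
is dominated by a member of $Z$. Thus $Z\se N(z)$ implies $z\in\Omega_i$. If $J$ is not affine, then by
Part (3) of the theorem all but finitely many late roots dominate every member of $Z$, so we may take
$Z$ to be a singleton. Now apply Parts (2) and (4) to each $\alpha\in Z$ with $C=3^{n_0}$, taking $m$
so large that $Z\se N(x_m)$, and use Lemma \ref{lemm:folds}. Since $C>1$, we have
$\alpha\ne-y\alpha_r$, so $\alpha\in N(yr)$ as well.
\end{proof}

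\subsection{Cancelling an initial segment}\label{sec:cancellation}
We measure leading terms by means of the $\calo$-modules
\[
\Lambda=\bigoplus_w\calo T_w=\bigoplus_w\calo C_w,\qquad
F=\bigoplus_w\calo v^{\la(w)}C_w,\qquad
M_k=v\inv F+v^{k-1}\Lambda .
\]
Thus $M_k$ has the basis $\{v^{\max(\la(w),k)-1}C_w\}$, and $M_k\se M_{k+1}$.

\begin{lemma}\label{lemm:lattices}\leavevmode
\begin{enumerate}
\item Every product $T_qT_p$ lies in $F$. It lies in $M_k$ unless $q\sim_Lp\inv$ and $\la(q)\ge k$.
\item If $\la(y)=k$ and $d\sim_Ly$ is distinguished, then $T_yT_d-v^kT_y\in M_k$, and
$v^kT_y\notin M_k$.
\item Modulo $v^{k-1}\Lambda$, each element of $M_k\cap v^k\Lambda$ is an integer combination of
elements $v^kT_y$ with $\la(y)>k$.
\item If $\psi\in M_k$ is supported in $W_Q$ and $\call(z)\cap Q=\emptyset$, then $\psi T_z\in M_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Lambda\Lambda\se F$ by the definition of $\la$, and $T_w\equiv C_w$ modulo $v\inv\Lambda$.
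Hence
\[
T_qT_p\equiv\sum_z\gamma_{q,p,z\inv}v^{\la(z)}C_z\pmod{v\inv F}.
\]
Parts (1)--(3) follow from Proposition \ref{prop:facts}.(3)--(4) and the basis of $M_k$. For (4), let
$w\in W_Q$. Then $C_wT_z\in\Lambda$, and by Proposition \ref{prop:facts}.(1) it involves only elements
$C_{w'}$ with $\la(w')\ge\la(w)$.
\end{proof}

For $y\in\Omega_j$ put $y^{(j)}=x_j\inv y$. For $\psi\in H$ supported in $\Omega_j$ put
$\psi^{(j)}=T_{x_j}\inv\psi$; this simply replaces each $T_y$ by $T_{y^{(j)}}$.

\begin{definition}
Let $D_i$ be the set of elements of $H$ that are supported in $\Omega_i$ and are $\calo$-linear
combinations of products $T_qT_p$ with $q\in\Omega_i$ and $p\in W$.
\end{definition}

The $\calo$-modules $D_i$ decrease with $i$. If $\varphi\in D_i$, then $\varphi^{(j)}\in F$ for
$0\le j\le i$, since $T_{x_j}\inv T_qT_p=T_{q^{(j)}}T_p$. We first construct elements of $D_i$ with a
prescribed leading term.

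\begin{prop}\label{prop:seed}
Let $i_0\le h\le i$. There is $m\ge i$ with the following property. Let $y\in\Omega_m$ satisfy
$\la(y^{(h)})=\la(y^{(m)})=k$, and suppose that
\[
\textup{(a)}\ \ \la(\hat y^{(h)})<k\qquad\text{or}\qquad\textup{(b)}\ \ \la(\hat y^{(m)})=k .
\]
Then there is $\varphi\in D_i$ such that $(\varphi-v^kT_y)^{(j)}\in M_k$ for $h\le j\le i$.
\end{prop}

\begin{proof}
Increasing $i$ strengthens the claim, so we may assume that Corollary \ref{coro:deep}.(2) applies to
$i$. Let $m_1$ be given by Corollary \ref{coro:remote} for $i$. We take $m\ge m_1$, subject to further
conditions below that do not depend on $y$.

Put $z=y$ in Case (a) and $z=\hat y$ in Case (b). The elements $z^{(j)}$ with $h\le j\le m$ all have
$\la$-value $k$, so they lie in one left cell. Let $d$ be its distinguished involution. We first find
$\varphi_0\in D_i$ with
\begin{equation}\label{eq:seed}
(\varphi_0-v^kT_z)^{(j)}\in M_k\qquad(h\le j\le i).
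\end{equation}

Consider pairs $(q,p)$ in which $q\in\Omega_i$ is a prefix of $z$. Call such a pair \emph{live} if
$\la(q^{(h)})=k$ and $q^{(h)}\sim_Lp\inv$. The pair $(z,d)$ is live. If $(q,p)$ is live and $r$ is an
$i$-remote descent of $q$, then $r\in\calr(q^{(h)})=\call(p)$, and
\begin{equation}\label{eq:step}
T_qT_p-T_{qr}T_{rp}=\xi\,T_qT_{rp}.
\end{equation}
The right side is supported in $\Omega_i$, so the left side lies in $D_i$. We call the passage from
$(q,p)$ to $(qr,rp)$ a \emph{step}.

Suppose that a sequence of steps leads from $(z,d)$ to a pair $(q,p)$ that is not live. Then
$\varphi_0=T_zT_d-T_qT_p$ lies in $D_i$. If $h\le j\le i$ and $\la(q^{(j)})\ge k$, then
$\la(q^{(h)})=k$ and $q^{(j)}\sim_Lq^{(h)}$ by Proposition \ref{prop:facts}.(2), so
$q^{(j)}\not\sim_Lp\inv$. Thus $T_{q^{(j)}}T_p\in M_k$ for all these $j$ by Lemma
\ref{lemm:lattices}.(1), and \eqref{eq:seed} follows from Part (2) of that lemma.

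\emph{Case} (a). We take steps along descents that shorten $y_\infty$. These are $i$-remote, since $q$
keeps the prefix $\hat y\in\Omega_m$. A pair with $q=\hat y$ is not live, so we reach a pair that is
not live. Now $\varphi=\varphi_0$ is as required.

\emph{Case} (b). Here $z^{(m)}\in W_J\times W_{J^\perp}$. By Proposition \ref{prop:facts}.(4)--(6), we
have $d=d_Jd_\perp$ with $d_J$ distinguished in $W_J$, with $d_\perp\in W_{J^\perp}$, and with
\begin{equation}\label{eq:dJ}
l(d_J)\le2\bigl(l(y_J)-(m-i_0)\bigr).
\end{equation}

Suppose that $J$ is affine. Then $l(d_J)$ is bounded independently of $y$, by Proposition
\ref{prop:facts}.(7). The product $T_zT_d$ is supported on elements of $uy_JwW_{J^\perp}$ with
$w\in W_J$ and $l(w)\le l(d_J)$. By Corollary \ref{coro:deep} these lie in $\Omega_i$ if $m$ is large,
so $\varphi_0=T_zT_d$ lies in $D_i$ and satisfies \eqref{eq:seed}.

Suppose that $J$ is not affine. As in the proof of Corollary \ref{coro:remote}, some late root $\alpha$
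dominates all of $N(x_{m_1})$. Take $m$ so large that Theorem \ref{thm:rays}.(3) holds for $\alpha$
and $m-i_0>|E|$. Then $uq_J\in\Omega_{m_1}$ for every prefix $q_J$ of $y_J$ with $l(q_J)\ge m-i_0$.
We take steps along descents in $J$. Suppose that after $n$ steps we have a live pair
$(uq_Jy_\perp,\,p_Jd_\perp)$. Then $p_J$ is a suffix of $d_J$ with the same $\la$-value, so
$p_J\sim_Ld_J$ and
\[
l(d_J)\le2l(p_J)=2l(d_J)-2n .
\]
By \eqref{eq:dJ} we get $l(q_J)=l(y_J)-n\ge m-i_0$. Therefore $uq_Jy_\perp\in\Omega_{m_1}$, and
Corollary \ref{coro:remote} provides a further step. Lengths decrease at each step, so we reach a pair
that is not live, and we obtain $\varphi_0$.

In both subcases $\varphi_0$ is supported in $\Omega_i\cap uW_Q$, and is a combination of products
$T_qT_p$ with $q\in\Omega_i$ and $p\in W_Q$. Put $\varphi=\varphi_0T_{y_\infty}$. It is a combination
of the products $T_qT_{py_\infty}$. By Corollary \ref{coro:deep}.(2), each $w\in\Omega_i\cap uW_Q$
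satisfies $wy_\infty=w\cdot y_\infty\in\Omega_i$, so $\varphi\in D_i$. The conclusion follows from
\eqref{eq:seed} and Lemma \ref{lemm:lattices}.(4).
\end{proof}

The error terms in Proposition \ref{prop:seed} may have degree greater than $k$. The next theorem
removes them, one degree at a time. Part (1) is the statement that we shall apply.

\begin{thm}\label{thm:cancellation}
Let $k,i\ge0$. The following hold for all sufficiently large $m\ge i$.
\begin{enumerate}
\item If $\psi\in H$ is supported in $\Omega_m$ and $\psi^{(j)}\in M_k$ for $i\le j\le m$, then
$\psi\in v\inv D_i+v^{k-1}\Lambda$. In particular, $\psi\in M_k$.
\item If $y\in\Omega_m$ and $\la(y^{(m)})\ge k$, then $v^kT_y\in D_i+v^{k-1}\Lambda$.
\end{enumerate}
\end{thm}

\begin{proof}
If either statement holds for some $m$, it holds for all larger $m$. We use descending induction on
$k$, for all $i$ at once. If $k>n_0$, then (2) is vacuous, and (1) holds because
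$M_k=v^{k-1}\Lambda$. Assume that both statements hold for $k+1$.

(1) Let $m'$ be a value of $m$ for which (2) holds for $(k+1,i)$, and let $m\ge m'$ be one for which
(1) holds for $(k+1,m')$. Since $M_k\se M_{k+1}$, we can write $\psi=v\inv\varphi+\psi'$ with
$\varphi\in D_{m'}$ and $\psi'\in v^k\Lambda$. Then $\psi'$ is supported in $\Omega_{m'}$, and
\[
(\psi')^{(m')}=\psi^{(m')}-v\inv\varphi^{(m')}\in M_k\cap v^k\Lambda .
\]
By Lemma \ref{lemm:lattices}.(3), modulo $v^{k-1}\Lambda$ the element $\psi'$ is an integer combination
of elements $v^kT_y$ with $y\in\Omega_{m'}$ and $\la(y^{(m')})\ge k+1$. By the choice of $m'$, each of
these lies in $v\inv D_i+v^{k-1}\Lambda$. This proves (1) for $k$ and all $i$.

(2) Choose $h_1\ge\max(i,i_0)$ such that (2) holds for $(k+1,i)$ with $m=h_1$. For $n=1$ and then
$n=2$, choose $i_n\ge h_n$ such that (1) holds for $(k,h_n)$ with $m=i_n$, and let $h_{n+1}$ be the
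number given by Proposition \ref{prop:seed} for $(h_n,i_n)$. We claim that $m=h_3$ works.

Let $y\in\Omega_m$ with $\la(y^{(m)})\ge k$. If $\la(y^{(h_1)})>k$, we are done by the choice of $h_1$.
Otherwise $\la(y^{(j)})=k$ for $h_1\le j\le h_3$. If $\la(\hat y^{(h_2)})=k$, then Case (b) of
Proposition \ref{prop:seed} applies with $n=1$. If $\la(\hat y^{(h_2)})<k$, then Case (a) applies with
$n=2$. In either case we obtain $\varphi\in D_{i_n}$ with $(\varphi-v^kT_y)^{(j)}\in M_k$ for
$h_n\le j\le i_n$. By (1), we have $\varphi-v^kT_y\in v\inv D_{h_n}+v^{k-1}\Lambda$, and hence
$v^kT_y\in D_i+v^{k-1}\Lambda$.
\end{proof}

\subsection{Finiteness of stubs and nuclei}\label{sec:finiteness}
We can now prove the two finiteness theorems. The first is used in the proof of the second.

\begin{thm}\label{thm:stubs}
Each left cell contains finitely many right stubs, and each right cell contains finitely many left
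stubs.
\end{thm}

\begin{proof}
By symmetry it suffices to treat a left cell. Let $k$ be its $\la$-value and $d$ its distinguished
involution. Suppose that it contains infinitely many right stubs, and apply Lemma \ref{lemm:konig} to
them. Take $m$ as in Theorem \ref{thm:cancellation} for $k$ and $i=1$. By Corollary
\ref{coro:deep}.(1), the cell contains a right stub $w\in\Omega_m$ such that $\psi=T_wT_d$ is supported
in $\Omega_m$. For $1\le j\le m$ we have $\la(w^{(j)})<k$, so $\psi^{(j)}=T_{w^{(j)}}T_d\in M_k$ by
Lemma \ref{lemm:lattices}.(1). Theorem \ref{thm:cancellation}.(1) gives $\psi\in M_k$, contrary to
Lemma \ref{lemm:lattices}.(2).
\end{proof}

\begin{thm}\label{thm:nuclei}
The group $W$ has finitely many nuclei.
\end{thm}

\begin{proof}
Suppose not. As $\la$ is bounded, infinitely many nuclei have the same $\la$-value $k$. Apply Lemma
\ref{lemm:konig} to them, and take $m$ as in Theorem \ref{thm:cancellation} for $k$ and $i=1$. Let $w$
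be a nucleus of $\la$-value $k$ in $\Omega_{m'}$, where $m'$ is large.

We claim that $w$ has an $m$-remote descent. By Corollary \ref{coro:remote}, we need only exclude the
case in which $J$ is affine and $w_\infty=1$. In that case write $w=w'\cdot w''$ with $w''\in W_J$ and
$\calr(w')\cap J=\emptyset$. Then $l(w'')\ge l(w_J)\ge m'-i_0$. The group $W_J$ has finitely many left
stubs by Theorem \ref{thm:stubs} and Proposition \ref{prop:facts}.(7). So for large $m'$, some proper
prefix $z$ of $w''$ satisfies $z\sim_Rw''$ in $W_J$. Then $w'z\sim_Rw$ by Proposition
\ref{prop:facts}.(5), which is impossible for a nucleus. The claim follows.

Let $r$ be an $m$-remote descent of $w$, and let $d\sim_Lw$ be distinguished. Then $r\in\call(d)$, and
as in \eqref{eq:step} the element
\[
\psi=T_wT_d-T_{wr}T_{rd}=\xi\,T_wT_{rd}
\]
is supported in $\Omega_m$. For $1\le j\le m$, the elements $w^{(j)}$ and $(wr)^{(j)}$ are proper
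factors of $w$, so $\psi^{(j)}\in M_k$ by Lemma \ref{lemm:lattices}.(1). Hence $\psi\in M_k$ by Theorem
\ref{thm:cancellation}.(1). We also have $T_{wr}T_{rd}\in M_k$, because $\la(wr)<k$. Thus
$T_wT_d\in M_k$, contrary to Lemma \ref{lemm:lattices}.(2).
\end{proof}

The following corollary completes the proof of Theorem \ref{thm:main1}.

\begin{corollary}\label{coro:cells}
For each $w\in W$, the number $\la(w)$ is the largest $\la$-value of a nucleus that is a factor of $w$.
A two-sided cell of $\la$-value $k$ consists of the elements of $W_k$ that have one of its nuclei as a
factor. A right cell of $\la$-value $k$ consists of the elements of $W_k$ that have one of its left
stubs as a prefix, and it has finitely many connected components in the Hasse diagram of the prefix
order.
\end{corollary}

\begin{proof}
A shortest factor of $w$ with $\la$-value $\la(w)$ is a nucleus, and a shortest such prefix $x$ is a
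left stub. Now apply Proposition \ref{prop:facts}.(2), which also shows that all elements between $x$
and $w$ in the prefix order lie in the right cell of $w$. The last claim follows from Theorem
\ref{thm:stubs}.
\end{proof}

\section{Enumeration via automata}\label{sec:automata}

To deduce Theorem \ref{thm:main2}, we must show that the set $X_z$ of elements with a given factor $z$
is regular. This needs proof, because the letters that form the factor can be arbitrarily far apart in
a given reduced word. We describe the possible positions of a factor in \S\ref{sec:positions} and
draw the consequences in \S\ref{sec:regularity}.

\subsection{Positions of a factor}\label{sec:positions}
Fix $z\in W$, and let $(p,q)$ be a reduced pair. Write $N_p(g)=N(g)\cap N(p)$ and
$N_q(g)=N(g)\cap N(q)$. The element $z$ is a factor of $p\inv q$ if and only if there is $g\in W$ such
that $p$, $g$, $g'=gz$ and $q$ lie in this order on a geodesic in the Cayley graph. By Proposition
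\ref{prop:roots}.(1), this means that
\begin{equation}\label{eq:witness}
N(g)\cup N(g')\se N(p)\cup N(q),\qquad N_p(g')\se N_p(g),\qquad N_q(g)\se N_q(g').
\end{equation}
We then call $g$ a \emph{witness} for $(p,q)$. We say that $g$ \emph{splits at} a prefix $b$ if
\[
g=b\cdot g_1\cdot g_2,\qquad\supp(g_1)\se\supp(g_2)^\perp,\qquad bN(g_1)\se N(p),\qquad
bN(g_2)\se N(q),
\]
and similarly for $g'$.

\begin{prop}\label{prop:positions}
There is a number $n$, depending only on $W$ and $z$, such that every witness $g$ for every reduced
pair $(p,q)$ satisfies one of the following conditions.
\begin{enumerate}
\item We have $g,g'\in uW_{J\cup J^\perp}$ for some affine $J$ and some $u$ with $l(u)\le n$ and
$N(u)\se N(p)\cup N(q)$.
\item Both $g$ and $g'$ split at prefixes of length at most $n$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $N_p(g)\setminus E$ is orthogonal to $N_q(g)\setminus E$, for a finite set $E$. By
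Lemma \ref{lemm:gate} below and the existence of joins, $g$ has a prefix $b$ with
$N(g)\cap E\se N(b)$ whose length is bounded in terms of $E$. We claim that $g$ splits at $b$. Read a
reduced word for $b\inv g$, and suppose that the part read so far has the required form $g_1g_2$. Say
that the next letter $t$ contributes a root $bg_1g_2\alpha_t$ in $N(p)$. This root is orthogonal to
$bN(g_2)$, which spans $bV_{\supp(g_2)}$. As $g_1g_2$ preserves $V_{\supp(g_2)}$, we get
$t\in\supp(g_2)^\perp$, and we can append $t$ to $g_1$. This proves the claim, and the same applies to
$g'$.

Now suppose that for every $n$ some witness $g_n$, for a pair $(p_n,q_n)$, satisfies neither condition.
We pass to subsequences freely and always take $n$ large. The argument below treats $g_n$ and $g_n'$
symmetrically. So by the first paragraph we may assume that there are nonorthogonal roots
\[
\alpha_n\in N_{p_n}(g_n),\qquad\beta_n\in N_{q_n}(g_n)
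\]
whose heights tend to infinity. Say that two roots in $N(p_n)\cup N(q_n)$ are \emph{on the same side}
if both lie in $N(p_n)$ or both lie in $N(q_n)$. This holds whenever their inner product is at least
$1$.

Let $e_n$ be a shortest prefix of $g_n$ with $\alpha_n\in N(e_n)$. Then $\alpha_n=-e_n\alpha_r$ for
every $r\in\calr(e_n)$. By Lemma \ref{lemm:konig} we may assume that $e_n\in\Omega_n$ for a minimal
ray, whose notation we adopt. Then $g_n\in\Omega_n$, and $g_n'\in\Omega_{i_0}$ by Corollary
\ref{coro:deep}.(1). Taking $r$ to be a descent of $(e_n)_\infty$, or of $(e_n)_J$ if
$(e_n)_\infty=1$, we see that $\alpha_n$ is an exit root or lies in $u\Phi_J$. We make two
observations.

(a) \emph{Each exit root in $N(g_n)$ is on the same side as all the other exit roots in $N(g_n)$ and
all the roots in $N(u)$.} Indeed, fix a nonempty finite set of late roots such that each root in
$N(u)$ is dominated by one of them, and apply Theorem \ref{thm:rays}.(2) to these late roots.

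(b) \emph{If $J$ is affine and the heights of $\rho_n\in N(g_n)\cap u\Phi_J$ tend to infinity, then
each exit root $\beta\in N(g_n)\cup N(g_n')$ is on the same side as $\rho_n$.} Indeed, we may assume
that $\rho_n=\rho_1+k_nu\delta$ with $k_n$ increasing to infinity. Then $\rho_1,\dots,\rho_n$ lie in
$N(g_n)$ and are on the same side, and all but $l(z)$ of them lie in $N(g_n')$. So
$\ip{\rho_j,\beta}>-1$ for some $j\ge n-l(z)$, and Proposition \ref{prop:roots}.(6) gives
$\ip{\rho_1,\beta}>ck_j-1\ge1$.

We claim that $\beta_n\in u\Phi_{J^\perp}$. If not, then each of $\alpha_n,\beta_n$ is an exit root or
lies in $u\Phi_J$. If $J$ were not affine, Theorem \ref{thm:rays}.(2)--(3) would put both on the same
side as a fixed late root. So $J$ is affine. As $\alpha_n$ and $\beta_n$ are on opposite sides, (a) and
(b) show that neither is an exit root. Applying (b) to both of them shows that $N(g_n)\cup N(g_n')$
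contains no exit root. Then $g_n,g_n'\in uW_Q$ and Condition (1) holds, a contradiction. This proves
the claim. Since $\alpha_n$ is not orthogonal to $\beta_n$, it must be an exit root.

It follows that any root $\lambda\alpha_n+\mu\beta_n\in N(g_n)$ with $\lambda\ne0$ lies outside
$u\Phi_Q$. It is therefore an exit root or a member of $N(u)$, and it lies in $N(p_n)$ by (a).
Repeating the argument with $\alpha_n$ and $\beta_n$ exchanged, and with a second ray, we find that
such a root lies in $N(q_n)$ if $\mu\ne0$. Hence $N(g_n)$ contains no root
$\lambda\alpha_n+\mu\beta_n$ with $\lambda\mu\ne0$.

We finish by producing such a root. Put $\theta=2\ip{\alpha_n,\beta_n}\ne0$. If $\theta<0$, then
$s_{\alpha_n}\beta_n=\beta_n-\theta\alpha_n$ lies in $N(g_n)$. If $\theta>0$, consider the roots
$\rho=\theta\alpha_n-\beta_n$ and $\rho'=\theta\beta_n-\alpha_n$. The root $u\inv\rho$ has a positive
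coefficient outside $Q$, so it is positive. Thus if $\rho<0$, then $-\rho\in N(u)\se N(g_n)$. The case
$\rho'<0$ is symmetric. If both roots are positive, then the equality
$\rho+\rho'=(\theta-1)(\alpha_n+\beta_n)$ shows that $\theta>1$, and applying $g_n\inv$ to it shows
that $\rho$ or $\rho'$ lies in $N(g_n)$. Each case gives a contradiction.
\end{proof}

\subsection{Regularity of cells}\label{sec:regularity}

\begin{prop}\label{prop:factors}
For every $z\in W$, the set $X_z$ is regular.
\end{prop}

\begin{proof}
Suppose first that $S$ is affine. By Proposition \ref{prop:roots}.(7), $\Phi^+$ is a finite union of
chains under dominance, and each $N(w)$ meets each chain in an initial segment. So the prefix order
embeds in a finite power of $\Z_{\ge0}$. By Dickson's lemma the upper set $X_z$ has finitely many
minimal elements, and Lemma \ref{lemm:cones} applies.

In general we use induction on $|S|$. It suffices to show that the pairs with a witness of either kind
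in Proposition \ref{prop:positions} are contained in a rectangular subset of $P(X_z)$.

For the first kind, we may fix $u$ and $J$. Put $Q=J\cup J^\perp$; we may assume that $z\in W_Q$. Let
$\pi(w)$ be the longest prefix of $u\inv w$ in $W_Q$, so that $N(\pi(w))=N(u\inv w)\cap\Phi_Q$. Let $Y$
be the set of reduced pairs $(p,q)$ such that $N(u)\se N(p)\cup N(q)$ and $z$ is a factor of
$\pi(p)\inv\cdot\pi(q)$. The first condition says that $p\inv q=(p\inv u)\cdot(u\inv q)$, so
$Y\se P(X_z)$. If $(p,q)$ has a witness $g$ of the first kind for $u$ and $J$, then $u\inv g$ is a
witness for $(u\inv p,u\inv q)$. Intersecting \eqref{eq:witness} with $\Phi_Q$ shows that it is a
witness for $(\pi(p),\pi(q))$, so $(p,q)\in Y$. Factors in $W_J\times W_{J^\perp}$ are tested
componentwise. Hence $Y$ is rectangular, by Lemma \ref{lemm:cones} and the proposition for $W_J$ and
$W_{J^\perp}$.

For the second kind, write $g=b\cdot g_1\cdot g_2$ and $g'=b'\cdot g_1'\cdot g_2'$ with
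$l(b),l(b')\le n$. Define the \emph{record} of this witness to consist of $b$, $b'$, $N_p(b)$,
$N_p(b')$, the supports of $g_1,g_2,g_1',g_2'$, and the element $w=(bg_1)\inv b'g_1'$. We have
$N(bg_1)=N(b)\cup N_p(g)$, and similarly for $g'$, so $l(w)\le2n+l(z)$. Thus there are finitely many
records.

Let $g$ and $\tilde g$ be witnesses with the same record, for $(p,q)$ and $(\tilde p,\tilde q)$
respectively, and suppose that $(p,\tilde q)$ is a reduced pair. Put $f=bg_1\tilde g_2$ and
$f'=b'g_1'\tilde g_2'$. Then
\[
f\inv f'=\tilde g_2\inv w\tilde g_2'=z,\qquad
N(f)=N_p(g)\sqcup N_{\tilde q}(\tilde g),\qquad
N(f')=N_p(g')\sqcup N_{\tilde q}(\tilde g').
\]
By \eqref{eq:witness}, $f$ is a witness for $(p,\tilde q)$. So if $A$ and $B$ are the sets of first and
second entries of the pairs having a witness with a given record, then the rectangular set
$(A\times B)\cap P(W)$ lies in $P(X_z)$.
\end{proof}

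We are ready to prove Casselman's conjecture.

\begin{thm}\label{thm:regular}
Every left, right and two-sided cell of $W$ is regular, and so is every set $W_k$.
\end{thm}

\begin{proof}
By Corollary \ref{coro:cells} and Theorem \ref{thm:nuclei}, the sets $W_k$ and the two-sided cells are
Boolean combinations of finitely many sets $X_z$. They are regular by Proposition \ref{prop:factors}.
By Corollary \ref{coro:cells} and Theorem \ref{thm:stubs}, a right cell is the intersection of some
$W_k$ with a finite union of sets as in Lemma \ref{lemm:cones}. Left cells are the inverses of right
cells.
\end{proof}

\begin{corollary}\label{coro:count}
There is a finite automaton that determines $\la(w)$ and the two-sided cell of $w$ from any reduced
word for $w$. If $X$ is a cell or one of the sets $W_k$, then $\sum_{w\in X}t^{l(w)}$ is rational.
\end{corollary}

\begin{proof}
For the first claim, take the product of automata for the sets $X_z$, where $z$ runs over the nuclei.
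The lexicographically least reduced words of the elements of $W$ form a regular language \cite{BH}.
Its intersection with the set of reduced words of elements of $X$ is regular and is in
length-preserving bijection with $X$. This gives the second claim.
\end{proof}

\section{The geometry of minimal rays}\label{sec:geometry}

It remains to prove Theorem \ref{thm:rays}. We give three lemmas on roots in \S\ref{sec:rootLemmas}
and the proof itself in \S\ref{sec:proof}. The Hecke algebra plays no part in this section.

\subsection{Lemmas on roots}\label{sec:rootLemmas}

\begin{lemma}\label{lemm:large}
Let $C\ge1$. All but finitely many positive roots $\sigma$ either have affine support or satisfy
$\ip{\sigma,\alpha_r}\ge C$ for some $r\in S$.
\end{lemma}

\begin{proof}
Suppose that $\sigma_1,\sigma_2,\dots$ are distinct positive roots with neither property. Their heights
tend to infinity, and we may assume that $\sigma_n/\hgt(\sigma_n)$ converges to a vector $\nu$. Then
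$\ip{\nu,\nu}=0$, and $\ip{\nu,\alpha_r}\le0$ for all $r$. Hence $\ip{\nu,\alpha_r}=0$ for
$r\in\supp(\nu)$, so each component of $\supp(\nu)$ is affine. For large $n$, the support of $\sigma_n$
is connected, is not affine, and contains $\supp(\nu)$. It therefore contains a vertex outside
$\supp(\nu)$ that is adjacent to $\supp(\nu)$. By Proposition \ref{prop:roots}.(5), there is $\eta>0$
with $\ip{\nu,\sigma_n}\le-\eta$ for all large $n$.

Write $\sigma_n=\lambda_n\nu+\tau_n$, with $\lambda_n$ maximal such that $\tau_n$ has nonnegative
coefficients. Then $\lambda_n/\hgt(\sigma_n)\to1$, so $\hgt(\tau_n)=o(\lambda_n)$. This contradicts
\[
1=\lambda_n\ip{\nu,\sigma_n}+\ip{\tau_n,\sigma_n}\le-\eta\lambda_n+C\hgt(\tau_n).\qedhere
\]
\end{proof}

The next lemma is closely related to the finiteness of the set of low elements; see \cite{DFHM}. We
include a direct proof.

\begin{lemma}\label{lemm:gate}
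For each $\beta\in\Phi^+$, the set $\{w:\beta\in N(w)\}$ has finitely many minimal elements in the
prefix order.
\end{lemma}

\begin{proof}
A minimal element $w$ has a unique right descent $r$, and $\beta=-w\alpha_r$. Suppose that
$\sigma\in N(w\inv)$ has $\ip{\sigma,\alpha_t}\ge1$ for some $t\in S$. Then $\sigma\succeq\alpha_t$, so
$t=r$ and $\beta\succeq-w\sigma>0$. Hence there are at most $K=l(s_\beta)$ such roots $\sigma$. By
Lemma \ref{lemm:large}, the other roots in $N(w\inv)$ lie in a fixed finite set or have affine support.

For affine $I$, we have $N(w\inv)\cap\Phi_I=N(w')$ with $w'\in W_I$. By the first paragraph, the alcove
of $w'$ lies at most $K$ parallel hyperplanes beyond each wall of the fundamental alcove of $W_I$. It
thus lies in a simplex that depends only on $K$. So $l(w')$ is bounded, and therefore so is $l(w)$.
\end{proof}

The last lemma is a form of the connection between dominance and the imaginary cone found by Fu
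\cite{FuCone}.

\begin{lemma}\label{lemm:convex}
Let $\alpha,\rho\in\Phi_J$ with $\rho\succeq\alpha$, and put $\theta=2\ip{\alpha,\rho}-1$. For all
$\beta\in\Phi^+\setminus\Phi_J$ we have
\[
\ip{\alpha,\beta}\ge\theta\ip{\rho,\beta}\qquad\text{and}\qquad
\ip{\rho,\beta}\le\theta\ip{\alpha,\beta}.
\]
\end{lemma}

\begin{proof}
Put $\nu=\rho-\alpha$, so that $s_\rho\nu=\theta\rho-\alpha$ and $s_\alpha\nu=\rho-\theta\alpha$. As
$W_J$ preserves $\Phi^+\setminus\Phi_J$, it suffices to prove that $\ip{\nu,\beta}\le0$ on this set. We
may assume that $\rho\ne\alpha$, and after applying an element of $W_J$, that $\rho$ and $-\alpha$ are
both positive. Suppose that $\ip{\nu,\beta}\ge\eta>0$. Then $\ip{\mu,\beta}\ge\eta/2$ for some
$\mu\in\{\rho,-\alpha\}$. Since $\ip{\nu,\mu}=1-\ip{\alpha,\rho}\le0$, the root
$s_\mu\beta\in\Phi^+\setminus\Phi_J$ satisfies $\ip{\nu,s_\mu\beta}\ge\eta$ and
$\hgt(s_\mu\beta)\le\hgt(\beta)-\eta$. Iterating gives a positive root of negative height, which is
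absurd.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rays}}\label{sec:proof}
Let $\Pi$ be the set of $x\in W$ with $N(x)\se N(\omega)$. By minimality and K\"onig's lemma,
\begin{equation}\label{eq:minimal}
\text{each $\alpha\in N(\omega)$ lies in $N(x)$ for all but finitely many $x\in\Pi$.}
\end{equation}
In particular, $\Pi\setminus\Omega_m$ is finite for each $m$.

\subsubsection{Part (1)}
If $J$ were disconnected, deleting the letters of one component after position $i_0$ would give a ray
with a smaller inversion set. So $J$ is connected.

For the second claim it suffices, by transitivity, to show that each $\alpha\in N(\omega)$ is dominated
by some other root in $N(\omega)$. Suppose that $\alpha$ is not. For large $m$, put
$\sigma=-x_m\inv\alpha\in N(x_m\inv)$. If $\sigma\succeq\kappa>0$, then $-x_m\kappa\in N(x_m)$
dominates $\alpha$, so $\kappa=\sigma$. Thus $\sigma$ lies in the finite set $\Sigma_0$. By Lemma
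\ref{lemm:gate}, $x_m\inv$ has a prefix $w$ with $\sigma\in N(w)$ and with length bounded independently
of $m$. Then $x_mw$ is a prefix of $x_m$ of length $m-l(w)$, and $\alpha\notin N(x_mw)$. This
contradicts \eqref{eq:minimal}.

Corollary \ref{coro:deep} is now available. If $-y\inv\alpha=w\alpha_t$, then $\alpha\notin N(ywt)$. So
Part (1) of the corollary gives the following.
\begin{equation}\label{eq:escape}
\text{If $\alpha\in N(\omega)$ and $E'\se\Phi$ is finite, then $-y\inv\alpha\notin E'$ for all
$y\in\Omega_m$, once $m$ is large.}
\end{equation}

The ray $s_{i_0+1}s_{i_0+2}\cdots$ is also minimal, and Parts (2)--(4) for it imply Parts (2)--(4) for
$\omega$, on applying $u$ and adding $N(u)$ to $E$. We therefore assume from now on that $i_0=0$ and
$u=1$.

\subsubsection{The affine case}
Only Part (2) needs proof. By Part (1) and Proposition \ref{prop:roots}.(7), the set $N(\omega)$
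contains a root $\alpha+k\delta$ with $ck\ge C+1$. Choose $m$ so that $N(x_m)$ contains this root. For
$y\in\Omega_m$ and an exit root $\beta\in N(y)$, we have
\[
\ip{\alpha,\beta}=\ip{\alpha+k\delta,\beta}-k\ip{\delta,\beta}>-1+ck\ge C .
\]

\subsubsection{The non-affine case}
Define a \emph{window} to be a set $N(x_j)\setminus N(x_i)$ such that every letter of $J$ occurs in
$s_{i+1}\cdots s_j$. Each window spans $V_J$, and there are windows disjoint from any given finite set.
We first show that for all $\alpha\in N(\omega)$ and $C\ge1$,
\begin{equation}\label{eq:separate}
\text{all but finitely many $\rho\in N(\omega)$ satisfy $\rho\succeq\alpha$ and
$\ip{\alpha,\rho}\ge C$.}
\end{equation}

Suppose that $x\inv\alpha$ has the same affine support $I$ for infinitely many $x\in\Pi$. Then
$I\subsetneq J$. Write each such $x$ as $x'\cdot x''$, with $x''\in W_I$ and
$\calr(x')\cap I=\emptyset$. Then $\alpha\in x'\Phi_I$, so $\alpha\notin N(x')$. By \eqref{eq:minimal},
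infinitely many of these $x$ have the same $x'$, and by \eqref{eq:minimal} again,
$N(\omega)\se N(x')\cup x'\Phi_I$. This is impossible, as windows span $V_J$. So $x\inv\alpha$ has
affine support for only finitely many $x\in\Pi$.

Now let $\rho\in N(\omega)$, and let $x$ be a shortest element of $\Pi$ with $\rho\in N(x)$. It has a
unique right descent $r$, and $\rho=-x\alpha_r$, so distinct roots $\rho$ give distinct elements $x$.
Put $\sigma=-x\inv\alpha$. By \eqref{eq:minimal}, \eqref{eq:escape}, the previous paragraph and Lemma
\ref{lemm:large}, for all but finitely many $\rho$ we have $\sigma\in N(x\inv)$ and
$\ip{\sigma,\alpha_t}\ge C$ for some $t\in S$. Then $\sigma\succeq\alpha_t$, so $t=r$. Applying $-x$
gives \eqref{eq:separate}.

\emph{Part} (2). By \eqref{eq:separate}, there is a window $Z$ such that $\rho\succeq\alpha$ and
$(2\ip{\alpha,\rho}-1)\varepsilon\ge C$ for all $\rho\in Z$. There is also $\rho'\in N(\omega)$ such
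that $\rho'\succeq\rho$ and $(2\ip{\rho,\rho'}-1)\varepsilon\ge1$ for all $\rho\in Z$. Choose $m$ with
$\rho'\in N(x_m)$. Let $y\in\Omega_m$, and let $\beta\in N(y)$ be an exit root. By Proposition
\ref{prop:roots}.(6), $\beta$ is not orthogonal to $V_J$, so $|\ip{\rho,\beta}|\ge\varepsilon$ for some
$\rho\in Z$. If $\ip{\rho,\beta}\le-\varepsilon$, then Lemma \ref{lemm:convex} gives
$\ip{\rho',\beta}\le-1$, which is impossible for two roots in $N(y)$. So
$\ip{\rho,\beta}\ge\varepsilon$, and Lemma \ref{lemm:convex} gives $\ip{\alpha,\beta}\ge C$.

\emph{Part} (3). Keep $Z$ and $m$, and let $\beta\in N(y)\cap\Phi_J$ be a root that does not dominate
$\alpha$. Then $\beta$ dominates no member of $Z$. So either $\beta$ is dominated by a member of $Z$,
or $|\ip{\rho,\beta}|<1$ for all $\rho\in Z$. Only finitely many positive roots are of the first kind.
If infinitely many positive roots in $\Phi_J$ were of the second kind, then a limit point of the
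vectors $\beta/\hgt(\beta)$ would be orthogonal to $Z$, and hence to $V_J$. This would make $J$ affine,
by Proposition \ref{prop:roots}.(7). So the roots of the two kinds form a finite set $E$.

\emph{Part} (4). By \eqref{eq:separate}, there is $\rho\in N(\omega)$ with $\rho\succeq\alpha$ and
$\ip{\alpha,\rho}>1$. Let $m$ be large, and let $y\in\Omega_m$ with $y_\infty=1$. The roots
$\sigma=-y\inv\alpha$ and $\sigma'=-y\inv\rho$ lie in $N(y_J\inv)$, and $\sigma\succeq\sigma'$. Hence
both lie in $V_{\supp(\sigma)}$. Since $\ip{\sigma,\sigma'}>1$, the form on this space is not positive
semidefinite, so $\supp(\sigma)$ is not affine. By \eqref{eq:escape} and Lemma \ref{lemm:large}, we have
$\ip{\sigma,\alpha_r}\ge C$ for some $r\in S$. Then $\sigma\succeq\alpha_r$, so $r\in\calr(y_J)$, and
$\ip{\alpha,-y\alpha_r}=\ip{\sigma,\alpha_r}\ge C$. This completes the proof of Theorem
\ref{thm:rays}. \qed

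\end{document}
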